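\documentclass[12pt,a4paper,leqno]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{propo}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Collisionless Equivariant Minimizers for Arbitrary Symmetry Groups in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the $n$-body problem in $\R^d$ with potential of degree $-\alpha$, and a finite symmetry group which makes the action coercive and does not force collisions. We prove that all equivariant local minimizers are collisionless when $\alpha$ is below an absolute constant, whatever the dimension, the group and the masses. No rotating circle property is required. The same holds in every dimension for $\alpha\ge 2/3$ if the symmetries fixing time form a cyclic group, and for all groups and all $\alpha\ge1$ if $d\le3$. Without coercivity the statement is false for every $\alpha\in(1,2)$, already for three bodies in the plane.

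\medskip\noindent\emph{MSC Subj. Class}: Primary 70F10; Secondary 70F16, 37C80, 70G75.
\end{abstract}

\section{Introduction}

Symmetric periodic solutions of the $n$-body problem can be sought as minimizers of the Lagrangian action among the loops which are equivariant under a finite group $G$. For a potential of degree $-\alpha$ with $\alpha<2$, collisions have finite action and must be ruled out. Marchal \cite{Ma,Ch} did this for fixed ends by averaging over a family of variations. Ferrario and Terracini \cite{FT} brought averaging to the equivariant setting. Their main theorem excludes collisions if every maximal isotropy subgroup of the time circle has the \emph{rotating circle property} or acts trivially on the indexes.

Ferrario \cite[(6.2)]{Fe1} had suggested that no such hypothesis is needed. This was confirmed for three bodies in the plane \cite{BFT1} and in space \cite{Fe2}, through a classification of the groups. For any number of bodies in $\R^3$, averages over spheres handle rotation groups with a free orbit of indexes \cite{Fe3}. More general potentials are treated in \cite{BFT2}, and Platonic symmetries with topological constraints in \cite{FGN}. The recent account \cite{Sy} still relies on the rotating circle property.

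Let $\X$ be the configuration space, $\Delta$ the collision set, and $\ker\tau$ the \emph{core} of $G$, that is, the subgroup fixing every time. We call $G$ \emph{admissible} if some equivariant loop avoids $\Delta$ and $\X^{\ker\tau}\smallsetminus\Delta$ is connected. For a coercive group the second condition follows from the first. Our main result is Theorem \ref{main}: \emph{there is an absolute constant $\alpha_0>0$ such that, for admissible $G$, all local minimizers are collisionless in each of the following cases:}
\begin{itemize}
\item[(a)] \emph{$0<\alpha\le\alpha_0$, for every $d$ and every $G$;}
\item[(b)] \emph{$\alpha\ge2/3$, for every $d$, if the core has cyclic image in $O(d)$;}
\item[(c)] \emph{$\alpha\ge1$ and $d\le 3$, for every $G$.}
\end{itemize}
Case (a) uses no classification, and $\alpha_0$ does not depend on $d$, $n$, $G$ or the masses. In no case is anything asked of the time-reversing symmetries, except that they do not force a collision. Example \ref{counter} shows that connectedness cannot be dropped.

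We do not obtain the whole range of exponents. The constant $\alpha_0$ is effective but very small, and we have not computed it. Apart from (b), the ranges $\alpha_0<\alpha<1$ for $d\le3$, and $\alpha_0<\alpha<2$ for $d\ge4$, are not settled here.

The blow-up technique and the average over circles are those of \cite{FT}. We add three variations. In the first, the displacement decays at a rate which turns the potential of each pair into an integral over a whole straight line, so that no pair can lose. The second is an averaged variation followed by a rigid rotation. The third spreads each body according to the Riesz equilibrium measure of a ball passing through the collision point.

The sections are the following.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Introduction.
\item Symmetry constraints.
\item Blow-ups.
\item Weak potentials.
\item Averaging estimates.
\item Cyclic cores.
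\item Rotation groups in space.
\item The main theorem.
\item Examples.
\end{enumerate}

\section{Symmetry constraints}

Let $V=\R^d$ and $\X=\{x\in V^n:\sum m_ix_i=0\}$, with norm $|x|^2=\sum m_i|x_i|^2$. Write $x_{ij}=x_i-x_j$ and $\Delta=\bigcup_{i<j}\{x_{ij}=0\}$. On $\Lambda=H^1(\T,\X)$ consider
\[
\A(x)=\int_\T\Big(\tfrac12|\dot x|^2+U(x)\Big)dt,\qquad U(x)=\sum_{i<j}m_im_j|x_{ij}|^{-\alpha}.
\]
A finite group $G$ acts on $\T$, on $V$ and on the indexes through homomorphisms $\tau\colon G\to O(2)$, $\rho\colon G\to O(d)$ and $\sigma\colon G\to\Sigma_n$, where $\sigma$ preserves the masses. It acts on $\X$ by $(gx)_{gi}=gx_i$, and $\Lambda^G$ consists of the loops with $x(gt)=gx(t)$. Local minimizers in $\Lambda^G$ are understood to have finite action. The action is coercive on $\Lambda^G$ exactly when $\X^G=0$ \cite[\S4]{FT}.

\begin{defi}
$G$ is \emph{bound to collisions} if every loop in $\Lambda^G$ meets $\Delta$. It is \emph{admissible} if it is not bound to collisions and $\X^{\ker\tau}\smallsetminus\Delta$ is connected. Connectedness means that each map $x\mapsto x_{ij}$ has rank at least $2$ on $\X^{\ker\tau}$.
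\end{defi}

\begin{lemma}\label{coercive}
If $\X^G=0$ and $G$ is not bound to collisions, then $G$ is admissible.
\end{lemma}
\begin{proof}
Take a collisionless $x\in\Lambda^G$. Its mean lies in $\X^G$, hence vanishes. If $x\mapsto x_{ij}$ had rank at most $1$ on $\X^{\ker\tau}$, then $x_{ij}(t)$ would stay in an open half-line and could not have mean zero.
\end{proof}

For $\alpha\ge2$ finite action excludes collisions. From now on
\[
\alpha=2a,\qquad 0<a<1,\qquad \beta=1-a .
\]

\section{Blow-ups}

We use two facts about a local minimizer, from \cite[\S\S4--7]{FT}; see also \cite{BFT2}.

First, it solves Newton's equations outside collision times. If it has a collision in an open interval containing no fixed point of a time reflection, then it has an isolated collision time there.

Second, let $0$ be an isolated collision time. Let $q$ be the motion of a cluster (a maximal set of at least two bodies meeting at time $0$) relative to its center of mass. Put
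\[
s(t)=((1+a)t)^{1/(1+a)},\qquad\text{so that}\qquad dt=s^a\,ds .
\]
The Lagrangian of $q$ is $O(|t|^{-2a/(1+a)})$. Along some sequence $\lambda\to0$, the paths $q^\lambda(t)=\lambda^{-1/(1+a)}q(\lambda t)$ converge in $C^1_{\rm loc}$ on $\pm t>0$ to collisionless solutions $s(|t|)\xi^\pm$ of the equations of the cluster.

Let $H\subset G$ be the stabilizer of the time $0$ and of the cluster, and $K=H\cap\ker\tau$, so that $[H:K]\le2$. Until Section \ref{sec:main}, the indexes, $\X$ and $U$ refer to the cluster alone. Put $E=\X^K$ and $W=\X^H$, and let $P\colon E\to W$ be the orthogonal projection. The stabilizers of an index $i$ are $K_i\subset H_i$. Restricting configurations to the cluster, we see that admissibility gives:
\begin{itemize}
\item[(N1)] each map $x\mapsto x_{ij}$ has rank at least $2$ on $E$;
\item[(N2)] $W$ contains a configuration without collisions.
\end{itemize}

We call $\xi\in E$ \emph{central} if $\bar q=s(t)\xi$ is a collisionless solution for $t>0$. With $r_{ij}=|\xi_{ij}|$, the equations give
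\begin{equation}\label{virial}
\tfrac12\,\xi\cdot z=\sum_{i<j}m_im_j\frac{\xi_{ij}\cdot z_{ij}}{r_{ij}^{2+2a}}\quad(z\in\X),
\qquad\text{so}\qquad U(\xi)=\tfrac12|\xi|^2 .
\end{equation}
A \emph{competitor} for $\xi$ is a path $y\colon[0,\infty)\to E$ of locally finite action, such that $y-\bar q$ is bounded and has derivative $O(1/t)$ at infinity. Put
\[
\D(y)=\lim_{T\to\infty}\big(\A(y;[0,T])-\A(\bar q;[0,T])\big).
\]
The limit exists, because the integrand is $O(t^{-1-a/(1+a)})$. The rescaling $y\mapsto\lambda y(t/\lambda^{1+a})$ multiplies $\D$ by $\lambda^\beta$. Suppose that after a time $t_1$ the competitor is $s\xi+Z(s)$, $s\ge1$, run with the clock $dt=s^ads$. Since the Lagrangian of $\bar q$ tends to $0$, the time shift costs nothing, and
\begin{multline}\label{shift}
\D(y)=\A(y;[0,t_1])-\frac{\frac12|\xi|^2+U(\xi)}{\beta}\\
+\int_1^\infty\Big[\tfrac12\big(|\xi+Z'|^2-|\xi|^2\big)s^{-a}+\big(U(s\xi+Z)-U(s\xi)\big)s^a\Big]ds .
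\end{multline}

\begin{defi}
The pair $(K,H)$ is \emph{resolvable} if the following holds.
\begin{itemize}
\item When $H\ne K$: every central $\xi$ has a competitor with $y(0)\in W$ and $\D(y)<0$.
\item When $H=K$: any two central $\xi^\pm$ have competitors with $y^+(0)=y^-(0)$ and $\D(y^+)+\D(y^-)<0$.
\end{itemize}
\end{defi}

\begin{propo}\label{blowup}
The pair attached to an isolated collision of a local minimizer is not resolvable.
\end{propo}
\begin{proof}
Suppose it is, and take competitors for the blow-ups. Interpolating linearly between $y$ and $\bar q$ on $[T,2T]$ changes $\D$ by $O(T^{-a/(1+a)})$. So we may assume that $y=\bar q$ for large $t$. If $H\neq K$, extend $y$ to $t<0$ by $H$-equivariance, which is possible as $y(0)\in W$. If $H=K$, use $y^-(-t)$ for $t<0$.

Join this path linearly to $q^\lambda$ on two unit intervals where it equals the blow-up. By dominated convergence, for small $\lambda$ in the sequence, the result has less action than $q^\lambda$ by a fixed amount. Scaling back, we get a centered $H$-equivariant variation of the cluster. It is supported in $|t|=O(\lambda)$, tends to $0$ in $H^1$, and lowers the action of the cluster by at least $c\lambda^{\beta/(1+a)}$.

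Add its translates under $G/H$. They concern different clusters or disjoint time intervals. The interactions between a cluster and the other bodies stay bounded, so they contribute $O(\lambda)$. As $\beta/(1+a)<1$, the total action decreases.
\end{proof}

\section{Weak potentials}

In this section $a\le1/8$ and $\nu=1-2a$. The letters $C,c$ denote positive absolute constants. For any vectors $\eta\ne0$ and $\eta'$,
\begin{equation}\label{segment}
\int_0^1|\eta+u\eta'|^{-2a}du\le\frac{16^a}{\nu}|\eta|^{-2a}.
\end{equation}
Indeed, projecting on $\eta$ reduces this to $\int_0^1|1+ku|^{-2a}du$. That integral is at most $4^a$ if $|k|\le1/2$, and at most $|k|^{-2a}4^a/\nu$ otherwise.

\begin{lemma}\label{onesided}
Either $\xi$ has a competitor with $y(0)\in W$ and $\D(y)<0$, or $|P\xi|^2\le Ca|\xi|^2$.
\end{lemma}
\begin{proof}
Go from $P\xi$ to $\xi$ at constant velocity in unit time, and then follow the ray. By \eqref{virial}, \eqref{shift} and \eqref{segment},
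\[
\D(y)\le U(\xi)\Big(1-\frac{|P\xi|^2}{|\xi|^2}+\frac{16^a}{\nu}-2\Big).\qedhere
\]
\end{proof}

The next variation is the key to this section. We write $\delta_{ij}^\perp$ for the component of $\delta_{ij}$ orthogonal to $\xi_{ij}$.

\begin{lemma}\label{line}
For $\delta\in E$ there is a competitor $y_\delta$ with $y_\delta(0)=\delta$, such that
\[
\frac{\D(y_\delta)+\D(y_{-\delta})}2\le Ca^2(|\xi|^2+|\delta|^2)
-a\sum_{i<j}m_im_j\Big[\frac{|\delta^\perp_{ij}|^\nu}{r_{ij}}+\big(r_{ij}^{-2a}-16^a|\delta_{ij}|^{-2a}\big)_+\Big].
\]
\end{lemma}
\begin{proof}
Let $y_\delta=u\xi+\delta$ for $t=u\in[0,1]$, and continue with $s\xi+s^{-a/\nu}\delta$, $s\ge1$. On the second part put $u=s^{\beta/\nu}$. Then $U(y_\delta)s^ads=(\nu/\beta)U(u\xi+\delta)\,du$.

In \eqref{shift}, the kinetic term linear in $\delta$ cancels between $\delta$ and $-\delta$, and the quadratic one is at most $Ca^2|\delta|^2$. Moreover $\D(y_0)=U(\xi)(1+1/\nu-2/\beta)=a^2|\xi|^2/(\nu\beta)$. What remains is $-\sum m_im_j(\nu I_\infty+aI_1)/\beta$, where for each pair
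\[
I_S=\frac12\int_{-S}^S\big(|u\xi_{ij}|^{-2a}-|u\xi_{ij}+\delta_{ij}|^{-2a}\big)du .
\]
In $I_\infty$, a translation of $u$ removes the component of $\delta_{ij}$ along $\xi_{ij}$. Hence
\[
I_\infty=\frac{|\delta_{ij}^\perp|^\nu}{r_{ij}}\int_0^\infty\big(u^{-2a}-(1+u^2)^{-a}\big)du\ \ge\ 2a\,\frac{|\delta_{ij}^\perp|^\nu}{r_{ij}} .
\]
Finally $I_1\ge0$ by rearrangement, and $\nu I_1\ge r_{ij}^{-2a}-16^a|\delta_{ij}|^{-2a}$ by \eqref{segment}.
\end{proof}

We now construct a random $\delta\in W$ which separates most pairs and is not parallel to them. Put $W_i=V^{H_i}$ and $W_i'=W_i\ominus V^H$. By (N2), for each $g\notin H_i$ some vector of $W_i$ is moved by $g$. The next lemma uses a covariance in extremal position, in the manner of John and Lewis.

\begin{lemma}\label{smallball}
Suppose $H_i\ne H$. There is a centered Gaussian vector $w\in W_i$ with $\E|w|^2=1$, such that for every $\varepsilon>0$ the proportion of the $g\notin H_i$ with $\E|w-gw|^2\le\varepsilon^2$ is at most $(72\varepsilon^2)^{1/3}$.
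\end{lemma}
\begin{proof}
Write $t_g=\E|w-gw|^2$. Among covariances of trace $1$ on $W_i$, choose one maximizing $\sum_{g\notin H_i}\log t_g$. Differentiating towards $e\otimes e$, for a unit vector $e\in W_i$, gives
\[
\sum_{g\notin H_i}|e-ge|^2/t_g\le|H| .
\]
The function $\sqrt{t_g}$ is subadditive and invariant under inversion. Let $B=\{g:t_g\le\varepsilon^2\}\supset H_i$ and $b=|B|/|H|$. The proportion in question is at most $b$, and we may assume $B\ne H_i$.

Let $M$ be the group generated by $B$, and $k$ its diameter in the word metric. The translates of $B$ by every third point of a geodesic are disjoint, so $k\le3/b$. Since $V^M\subsetneq W_i$, we can take a unit $e\in W_i$ orthogonal to $V^M$. Its $M$-orbit has mean zero, so some element of $M$ moves $e$ by at least $\sqrt2$. Hence $|e-g_0e|\ge\sqrt2/k$ for some $g_0\in B$.

For every $g\in B$ we then have $|e-ge|^2+|e-gg_0e|^2\ge k^{-2}$, while $t_g,t_{gg_0}\le4\varepsilon^2$. Summing over $g\in B$ gives $|B|/(8k^2\varepsilon^2)\le|H|$, and so $b^3\le72\varepsilon^2$.
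\end{proof}

For a subspace $S\neq0$, let $N_S$ be the isotropic Gaussian in $S$ with $\E|N_S|^2=1$, and let $N_0=0$. Choose an index $i$ in each $H$-orbit and put
\[
v_i=N_{W_i}+N_{W_i'}+w,\qquad v_{gi}=gv_i .
\]
All these Gaussians are independent, and $w$ is omitted if $H_i=H$. Let $\av{f}$ be the average of $f_{ij}$ over the pairs $i<j$, with weights proportional to $m_im_j$.

For indexes in different orbits, (N2) gives $\E|v_{ij}|^2\ge1$. Any centered Gaussian vector $X$ satisfies $\E|X|^{-1/4}\le C(\E|X|^2)^{-1/8}$. So Lemma \ref{smallball} gives $\av{\E|v_{ij}|^{-1/4}}\le C$, and by Jensen's inequality
\begin{equation}\label{negmoment}
16^a\av{\E|v_{ij}|^{-2a}}\le1+Ca .
\end{equation}

\begin{lemma}\label{transverse}
Let $\ell^2=\av{r_{ij}^2}$ and $\omega_{ij}=\E|\xi_{ij}\wedge v_{ij}|$. Then
\[
\av{r}\le C\Big(\av\omega+\sqrt{\ell\av\omega}+\ell\,\frac{|P\xi|}{|\xi|}\Big),
\]
and the last term can be omitted if $H=K$.
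\end{lemma}
\begin{proof}
Put $R_i=|\xi_i|$. Put $p_i=|(P\xi)_i|$ if $H\ne K$, and $p_i=0$ if $H=K$. For any vector $\eta$, the quantity $\E|\eta\wedge N_S|$ is at least $c|\eta|$ if $\dim S\ge2$, and at least $c\dist(\eta,S)$ if $\dim S=1$. Adding an independent centered term can only increase it.

Condition (N1) has two consequences. If $K_i\neq K$, then $\dim(V^{K_i}\ominus V^K)\ge2$. If two indexes are fixed by $K$, then $\dim V^K\ge2$.

\emph{Indexes in different $H$-orbits.} We claim that
\begin{equation}\label{different}
r_{ij}^2\le C\omega_{ij}(R_i+R_j)+r_{ij}(p_i+p_j).
\end{equation}
This is clear if $W_i$ or $W_j$ has dimension at least $2$. Otherwise the consequences of (N1) show that $H\ne K$, and that $H_l\ne K_l$ for $l=i,j$. Then $(P\xi)_l=P_l\xi_l$, where $P_l$ is the orthogonal projection onto $W_l$.

If both spaces are lines, write $r_{ij}^2=\xi_{ij}\cdot\xi_i-\xi_{ij}\cdot\xi_j$ and use
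\[
|\xi_{ij}\cdot\xi_l|\le\dist(\xi_{ij},W_l)R_l+r_{ij}p_l .
\]
If $W_j=0$, then (N2) shows that $j$ is fixed by $H$ and that $W_i$ is a line. So $\xi_j\in V^K$ and $P_i\xi_j\in V^H=0$. Thus $|P_i\xi_{ij}|=p_i$ and $r_{ij}\le C\omega_{ij}+p_i$. This proves \eqref{different}.

\emph{Indexes in one $H$-orbit $O$, with $|O|\ge2$.} Let $\xi_i'=\xi_i-\avg_O\xi_j$. Let $n_i$ be the part of $v_i$ coming from $N_{W_i'}$, which has mean zero over $O$. With $b_i=\xi_i'\wedge n_i$ and $\bar b=\avg_Ob_i$,
\[
\avg_{j\in O}\ \xi_{ij}\wedge n_{ij}=b_i+\bar b .
\]
Since $\avg_i|b_i+\bar b|\ge2|\bar b|$, it follows that $\avg_i\E|b_i|\le\frac32\avg_{i,j}\omega_{ij}$.

By (N2), $W_i'\ne0$. If $\dim W_i'\ge2$, which is always so when $H=K$, then $|\xi_i'|\le C\,\E|b_i|$. Otherwise $W_i'=\R e_i$, with unit vectors $e_{gi}=ge_i$. In that case $O$ is a single $K$-orbit or consists of two indexes fixed by $K$, and either way $\xi_i'\cdot e_i$ does not depend on $i$. It therefore equals $\avg_O(P\xi)_j\cdot e_j$, and $|\xi_i'|\le C\,\E|b_i|+\avg_Op_j$. Summing over the pairs in $O$,
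\[
\sum r_{ij}\le C\sum(\omega_{ij}+p_i+p_j).
\]

To conclude, note that \eqref{different} gives $r_{ij}\le C\sqrt{\omega_{ij}(R_i+R_j)}+p_i+p_j$. The identity $\sum_{i<j}m_im_jr_{ij}^2=|\xi|^2\sum m_i$ gives
\[
\av{R_i^2+R_j^2}\le\ell^2,\qquad\av{p_i^2+p_j^2}\le\ell^2|P\xi|^2/|\xi|^2 .
\]
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{propo}\label{weak}
There is an absolute $\alpha_0>0$ such that, for $\alpha\le\alpha_0$, every pair $(K,H)$ satisfying {\rm(N1)} and {\rm(N2)} is resolvable.
\end{propo}
\begin{proof}
If $H\ne K$, we may assume $|P\xi|^2\le Ca|\xi|^2$, by Lemma \ref{onesided}. Let $\bar v\in V^H$ be the center of mass of $v$, and $\delta=\ell(v-\bar v)\in W$. The law of $\delta$ is symmetric, and $\E|\delta|^2=|\xi|^2\av{\E|v_{ij}|^2}\le C|\xi|^2$. We show that $\E\D(y_\delta)<0$.

Suppose not. Put $\varrho_{ij}=r_{ij}/\ell$ and $N=\av{\varrho^{-2a}}$. Lemma \ref{line}, \eqref{virial} and \eqref{negmoment} give
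\[
\av{\E|v_{ij}^\perp|^\nu/\varrho_{ij}}+(N-1-Ca)_+\le CaN .
\]
For small $a$ this forces $N\le1+Ca$, and hence $\av\varrho\ge N^{-1/(2a)}\ge c$. It also forces $\av{\E|v^\perp|^\nu/\varrho}\le Ca$. By H\"older's inequality,
\[
\frac{\av\omega}\ell=\av{\varrho\,\E|v^\perp|}\le
\av{\E|v^\perp|^\nu/\varrho}^{1/5}\av{\varrho^2}^{3/5}\av{\E|v_{ij}|^{5-\nu}}^{1/5}\le Ca^{1/5}.
\]
Lemma \ref{transverse} now gives $c\le Ca^{1/10}$, which is false for small $a$.

If $H=K$, apply this to $\xi^+$ and $\xi^-$ with the same $v$. Rescale both competitors so that they start at $v-\bar v$. Their sum of $\D$'s then has negative expectation.
\end{proof}

\section{Averaging estimates}

Following \cite{FT}, put $S(\eta,\delta)=\int_0^\infty s^a(|s\eta+\delta|^{-2a}-|s\eta|^{-2a})\,ds$. It is homogeneous of degree $\beta$ in $\delta$. The negative part of the integrand has integral $O(|\delta|^\beta)$, which justifies the exchanges of integrals below. It is proved in \cite[\S8]{FT} that the mean of $S$ over a circle is negative. We need its value.

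\begin{lemma}\label{circle}
If $\delta$ is uniform on a circle of radius $b$ centered at $0$, then
\[
\E S(\eta,\delta)\le-c_a\,b^\beta|\eta|^{-1-a},\qquad
c_a=\frac{\Gamma(\frac{1+a}2)^2\,\Gamma(1-a)}{2\,\Gamma(a)\,\Gamma(\frac{3-a}2)^2},
\]
with equality if $\eta$ lies in the plane of the circle.
\end{lemma}
\begin{proof}
Let $|\eta|=1$. By homogeneity we may replace $\delta$ by a standard Gaussian $X$ in the plane, and divide by $\E|X|^\beta=2^{\beta/2}\Gamma(\frac{3-a}2)$. Write $|y|^{-2a}=\Gamma(a)^{-1}\int_0^\infty\lambda^{a-1}e^{-\lambda|y|^2}d\lambda$. We have
\[
\E e^{-\lambda|s\eta+X|^2}\le(1+2\lambda)^{-1}e^{-\lambda s^2/(1+2\lambda)},
\]
with equality for $\eta$ in the plane. Integrating in $s$, and putting $u=2\lambda$, gives
\[
\E S(\eta,X)\le\frac{2^{\beta/2}\Gamma(\frac{1+a}2)}{2\Gamma(a)}\int_0^\infty u^{(a-3)/2}\big[(1+u)^{(a-1)/2}-1\big]du .
\]
By parts, the last integral equals $-B(\frac{1+a}2,1-a)$.
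\end{proof}

Applying this to the competitors $s\xi+\delta$, we obtain the criterion which underlies \cite{FT} and \cite{Fe3}.

\begin{lemma}\label{standard}
Suppose that $\delta\in W$ is random, bounded and non-zero, and that each $\delta_{ij}$ is a mixture of uniform laws on centered circles, radius $0$ being allowed. Then $(K,H)$ is resolvable.
\end{lemma}

For the rest of this section $a\ge1/2$. Let $\zeta\in\R^3$ have density proportional to $(1-|z|^2)^{a-3/2}$ on the unit ball; for $a=1/2$, let it be uniform on the unit sphere. This is the Riesz equilibrium measure \cite{La}. Its projection on a plane has density $\frac a\pi(1-|z|^2)^{a-1}$, and each coordinate has variance $1/(2+2a)$. Put
\[
V_2=\frac{\pi a}{\sin\pi a},\qquad V_3=\E|\zeta|^{-2a}=\frac{\Gamma(1+a)\Gamma(\frac32-a)}{\Gamma(\frac32)} .
\]
The next lemma is a form of the equilibrium property of ellipsoids; compare \cite{MRST}.

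\begin{lemma}\label{ellipsoid}
Let $A\colon\R^3\to\R^m$ be linear and onto, with $m=2$ or $3$ and singular values $A_k$. For every $z\in\R^m$,
\[
\E|A\zeta+z|^{-2a}\le V_m\avg_{w\in S^{m-1}}\Big(\sum A_k^2w_k^2\Big)^{-a},
\]
with equality if $z$ lies in the image of the closed unit ball.
\end{lemma}
\begin{proof}
For $m=2$, write $A$ as an orthogonal projection followed by an invertible map $A_0$. Use polar coordinates centered at $-A_0^{-1}z$. A chord $[t_1,t_2]$ of the unit disc with direction $w$ contributes
\[
\frac a\pi|A_0w|^{-2a}\int_{t_1}^{t_2}|t|^{1-2a}\big((t-t_1)(t_2-t)\big)^{a-1}dt .
\]
If $t_1\le0\le t_2$, the integral equals $\pi/\sin\pi a$; this is the classical formula for the equilibrium potential of an interval \cite[Ch.~II]{La}. Otherwise it is smaller, by monotonicity. For $m=3$, note that $|y|^{-2a}$ is a constant times the mean of the same kernel over all plane projections of $y$.
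\end{proof}

\begin{lemma}\label{tail}
If $Z\in\R^3$ is bounded and has a rotation invariant law, then
\[
\int_1^\infty s^a\big(\E|s\eta+Z|^{-2a}-|s\eta|^{-2a}\big)ds\le(2a-1)|\eta|^{-2a}.
\]
\end{lemma}
\begin{proof}
We may take $Z$ uniform on a sphere, of radius $|\eta|/x$. The left side is then $|\eta|^{-2a}x^{-\beta}\int_x^\infty w^a(F(w)-w^{-2a})\,dw$, where
\[
F(w)=\frac{(1+w)^{2\beta}-|1-w|^{2\beta}}{4\beta w}=w^{-2a}F(1/w).
\]
For $w<1$, the binomial series gives $F=1+\sum_{k\ge1}f_kw^{2k}$, with $0\le f_k\le\frac{2a-1}{2k+1}$. So $F-\min(1,w^{-2a})$ is non-negative, and its integral against $w^a\,dw$ is
\[
Q=\sum_{k\ge1}f_k\Big(\frac1{2k+1+a}+\frac1{2k-1+a}\Big)\le\tfrac23(2a-1).
\]
Here the first term is at most $\frac{20}{63}(2a-1)$, and the $k$-th is at most $2(2a-1)/(4k^2-1)$. This settles the case $x\ge1$.

For $x<1$, let $Q'=\int_0^1(w^{-a}-w^a)\,dw=\frac{2a}{\beta(1+a)}>Q$. The coefficient of $|\eta|^{-2a}$ is at most $x^{-\beta}Q$, and also at most $x^{-\beta}(Q-Q')+1/\beta$. The convex combination eliminating $x$ gives $Q/(\beta Q')\le\frac32Q$.
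\end{proof}

\section{Cyclic cores}

In this section and the next we assume that $K$ acts faithfully on $V$ and on the indexes. This is no restriction. Let $K_0\subset K$ be the kernel of the action on the indexes. It is normal in $H$, and the bodies of a configuration in $E$ lie in $V^{K_0}$. Replace $V$ by $V^{K_0}$, and the groups by their quotients by $K_0$. By (N1), an element of $K$ which is trivial on $V^{K_0}$ fixes all indexes.

For an $H$-invariant subspace $\Pi\subset V$, put $W(\Pi)=W\cap\Pi^n$.

\begin{lemma}\label{planes}
If $K$ is cyclic, there is an $H$-invariant $\Pi$ with $W(\Pi)\ne0$, such that either
\begin{itemize}
\item[(i)] $\Pi$ has an orthogonal complex structure commuting with $H$; or
\item[(ii)] $\Pi$ is a plane, $H\neq K$, the group $K$ acts on $\Pi$ by rotations, and $H\smallsetminus K$ acts by reflections.
\end{itemize}
\end{lemma}
\begin{proof}
Split $V$ into irreducible $H$-modules $V_l$, so that $W=\bigoplus W(V_l)$. Since $H$ has a cyclic subgroup of index at most $2$, each $V_l$ has an invariant complex structure, or is a plane as in (ii), or is a line.

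So we may assume that $W(V_l)\neq0$ only for lines. By (N2), the square of a generator $g$ of $K$ then fixes all indexes, and so $g^2=1$. Let $V_0=V$ if $g=1$, and let $V_0$ be the $(-1)$-eigenspace of $g$ otherwise. By (N1) and (N2), $\dim V_0\ge2$, and $V_0$ contains an invariant line $V_l$ with $W(V_l)\ne0$.

For $h\in H$, the element $h^2\in K$ is a scalar on $V_0$ and is the identity on $V_l$. So $h$ is an involution on $V_0$. Hence $V_0$ contains a second invariant line, orthogonal to $V_l$. Their sum satisfies (i) or (ii).
\end{proof}

\begin{propo}\label{cyclic}
If $K$ is cyclic and $\alpha\ge2/3$, then $(K,H)$ is resolvable.
\end{propo}
\begin{proof}
In case (i), apply Lemma \ref{standard} to $e^{\theta J}\delta$, where $J$ is the complex structure and $0\neq\delta\in W(\Pi)$.

In case (ii), let $J$ be the quarter turn of $\Pi$, extended by $0$ on $\Pi^\perp$. It commutes with $K$. Let $\delta\in W(\Pi)$ be bounded, with a symmetric law, and let $\theta$ be independent and uniform on $[-\pi/2,\pi/2]$. For a smooth, compactly supported $\psi$ with $\psi(0)=1$, put
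\[
y=e^{-\theta\psi(s)J}\big(s\xi+e^{\theta J}\delta\big),\qquad s=s(t).
\]
Then $y(0)=\delta\in W$. The outer rotation does not change the potential, and $e^{\theta J}\delta_{ij}$ is a mixture of circles. Let $z\in E$ be the projection of $\xi$ on $\Pi^n$. The kinetic terms which are odd in $\delta$ have mean zero, so
\[
\E\D(y)\le\frac{\pi^2}{24}\int_0^\infty\psi'^2\big(s^2|z|^2+\E|\delta|^2\big)s^{-a}ds
-c_a\sum_{i<j}m_im_j\frac{\E|\delta_{ij}|^\beta}{r_{ij}^{1+a}} .
\]
If $z=0$, take any $\delta\ne0$ and let $\psi$ vary slowly.

Otherwise fix $h\in H\smallsetminus K$ and take
\[
\delta=\big(e^{\varphi J}z+e^{-\varphi J}hz\big)/\sqrt2\in W(\Pi),
\]
with $\varphi$ uniform on the circle. Then $\E|\delta|^2=|z|^2$. Jensen's formula gives $\E\log|\delta_{ij}|\ge\log(|z_{ij}|/\sqrt2)$, so $\E|\delta_{ij}|^\beta\ge2^{-\beta/2}|z_{ij}|^\beta$. Since $|z_{ij}|\le r_{ij}$, \eqref{virial} gives
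\[
\sum m_im_j|z_{ij}|^\beta r_{ij}^{-1-a}\ \ge\ \sum m_im_j|z_{ij}|^2r_{ij}^{-2-2a}=\tfrac12|z|^2 .
\]
The infimum of $\int\psi'^2(1+s^2)s^{-a}ds$ is $\big(\int_0^\infty s^a(1+s^2)^{-1}ds\big)^{-1}=\frac2\pi\cos\frac{\pi a}2$. It therefore suffices that
\[
\frac\pi6\cos\frac{\pi a}2<2^{-\beta/2}c_a .
\]
At $a=1/3$ the two sides are $0.453\ldots$ and $0.461\ldots$. The left side decreases in $a$. The right side increases, because the digamma function is increasing.
\end{proof}

\section{Rotation groups in space}

\begin{propo}\label{space}
If $d\le3$ and $\alpha\ge1$, then $(K,H)$ is resolvable.
\end{propo}

By (N1), $K$ contains no reflection. The finite subgroups of $O(2)$ and $O(3)$ without reflections are cyclic, except for the rotation groups $D_p$ (of order $2p\ge4$), $T$, $O$ and $I$. By Proposition \ref{cyclic}, we may assume that $K$ is one of these. Then $V^K=0$. By (N1), every $K$-orbit of indexes is free, except possibly for one fixed index, whose body is at the origin.

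Suppose that $\rho(H)\subset SO(3)$ and that some $H_i$ is trivial; this includes the case $H=K$. As in \cite{Fe3}, take $\delta_i$ uniform on a sphere, $\delta_{gi}=g\delta_i$, and $\delta=0$ on the other orbits. Then Lemma \ref{standard} applies.

In the remaining cases $H\neq K$, and $P=(1+h)/2$ for any $h\in H\smallsetminus K$. Put $T_u=P+u(1-P)$ for $0\le u\le1$. There are two kinds of free $K$-orbits.
\begin{itemize}
\item An orbit is \emph{exchanged} with another one by $h$. This now happens only if $\det\rho(h)=-1$.
\item An orbit is \emph{preserved} by $h$. Then $H_i=\{1,h_i\}$ and $(T_uy)_i=(P_i+u(1-P_i))y_i$, where $P_i$ projects onto $W_i=V^{h_i}$. By (N2), $W_i$ is not contained in an axis of $K$.
\end{itemize}
If $W_i$ is a line $\R e$, with $|e|=1$, then $h_i$ is a half-turn and $K$ has index $2$ in a rotation group. So either $K=T\subset O$ and $e=(1,1,0)/\sqrt2$, in suitable coordinates, or $K=D_p\subset D_{2p}$ and $e$ bisects two adjacent horizontal axes of $K$.

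\subsection*{The variation}
Put $R_i=|\xi_i|$. Choose an index $i$ in each free $K$-orbit, and let $Z_i$ be an independent copy of $R_i\zeta$. Extend to $Z\in E$, and put $Y=\xi+Z$. The competitor first follows the segment
\[
y=\kappa PY+w(1-P)Y=\kappa T_uY,\qquad 0\le w\le1,\quad\kappa=\frac{5-2w}3,\quad u=\frac w\kappa,
\]
from $\frac53PY\in W$ to $Y$. Then it follows $s\xi+Z$, $s\ge1$. On the segment we use the clock
\[
dt=\frac{\Omega}{1+a}\,u^{2a-1}\kappa^{2a}du,\qquad\Omega=\Omega(a)=\frac{(20+9a)(11-6a)}{90(3-2a)} .
\]

Let $v=1/(2+2a)$. Then $\E|Z|^2=3v|\xi|^2$. Also $\E|(1-P)Z|^2\le2v|\xi|^2$, because $1-P_i$ has rank at most $2$ on a preserved orbit, while two exchanged orbits contribute half of their variance. So the mean squared length of the segment is at most $(1+22v/9)|\xi|^2$. Since $du=\frac53\kappa^{-2}dw$, the mean kinetic action on the segment is at most
\[
\frac{|\xi|^2}2\Big(1+\frac{22v}9\Big)\frac{1+a}\Omega\int_0^1w^{1-2a}\Big(1-\frac{2w}5\Big)dw=\frac{|\xi|^2}{2\beta}.
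\]
By \eqref{shift}, $\E\D(y)\le\mathcal J(U)$, where $\mathcal J$ is the linear functional
\[
\mathcal J(f)=\frac\Omega{1+a}\int_0^1u^{2a-1}\E f(T_uY)\,du-\frac{f(\xi)}\beta+\int_1^\infty s^a\big(\E f(s\xi+Z)-f(s\xi)\big)ds .
\]
We show that $\mathcal J$ is negative on the interaction of two orbits and on the internal potential of one orbit.

\subsection*{Some elementary bounds}
Put
\[
\Phi(x)=\sum_{k\ge0}\frac{(1-x^2)^k}{2k+1}=\frac{\operatorname{artanh}\sqrt{1-x^2}}{\sqrt{1-x^2}},\qquad
\Theta_D(a)=\Omega(a)\Big(\frac1{2a}+D\Big).
\]
Substituting $u^2/(x^2+(1-x^2)u^2)$ in the first integral below, and $2u/(1+u)$ in the second, gives for $a\ge1/2$
\begin{align}
\int_0^1\frac{u^{2a-1}du}{(x^2+(1-x^2)u^2)^a}&=\sum_{k\ge0}\frac{(1-x^2)^k}{2k+2a}\le\frac1{2a}+\Phi(x)-1,\label{int1}\\
\int_0^1u^{2a-1}\Big(\frac{1+u}2\Big)^{-2a}du&=\sum_{k\ge0}\frac{2^{-k}}{k+2a}\le\frac1{2a}+2\log2-1.\label{int2}
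\end{align}
The function $\Phi(x)+\log x=1-\sum_{k\ge1}(1-x^2)^k/(2k(2k+1))$ is concave in $x^2$. So, for random $x\in(0,1]$,
\begin{equation}\label{concave}
\E\Phi(x)\le\E\log\frac1x+\begin{cases}0.8546&\text{if }\E x^2=1/3,\\0.8276&\text{if }\E x^2=1/4.\end{cases}
\end{equation}
Partial fractions show that $\Omega$ and $\Omega/a$ are convex on $[1/2,1]$. Hence so is $\Theta_D$ for $D\ge0$. Note that $\Omega(1/2)=49/45$ and $\Omega(1)=29/18$.

\subsection*{Two different orbits}
Let $i,j$ lie in different $K$-orbits, with $R=R_i\ge R_j$. Then $(T_uY)_{ij}=AZ_i+z$, with $z$ independent of $Z_i$, and there are three cases.
\begin{itemize}
\item If the orbit of $i$ is preserved, $A=P_i+u(1-P_i)$.
\item If $j=h'i$ with $h'\in H\smallsetminus K$, then $A=\frac{1+u}2-\frac{1-u}2\rho(h')$. Here $\rho(h')$ has the eigenvalue $-1$.
\item Otherwise $A=\frac{1+u}2$.
\end{itemize}
In the first two cases the singular values of $A$ are at least $1,u,u$. Apply Lemma \ref{ellipsoid}, and then either \eqref{int1} and \eqref{concave} with $x$ uniform on $[0,1]$, or \eqref{int2}. Together with Lemma \ref{tail}, this gives
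\[
\mathcal J(|y_{ij}|^{-2a})\le\frac{V_3\,\Theta_{0.855}}{1+a}R^{-2a}-\Big(\frac1\beta-(2a-1)\Big)r_{ij}^{-2a}.
\]
As $j$ runs over its orbit, $r_{ij}^2$ has mean $R_i^2+R_j^2\le2R^2$. So $r_{ij}^{-2a}$ has mean at least $2^{-a}R^{-2a}$, and it suffices to prove
\begin{equation}\label{pairs}
\frac{2^aV_3}{1+a}\,\Theta_{0.855}<\frac1\beta-(2a-1).
\end{equation}
Put $\epsilon=a-1/2$. The first factor is log-convex, with values $2\sqrt2/3$ at $a=1/2$ and $2$ at $a=1$. So it is at most $0.9429\,e^{1.505\epsilon}$. By convexity $\Theta_{0.855}\le2.02+0.33\epsilon$. The left side of \eqref{pairs} is therefore at most
\[
1.905\,e^{1.67\epsilon}\le1.905+3.182\epsilon+3.83\epsilon^2 .
\]
The right side is at least $2+2\epsilon+8\epsilon^2$. The difference $0.095-1.182\epsilon+4.17\epsilon^2$ has negative discriminant, which proves \eqref{pairs}.

\subsection*{A single orbit}
The internal potential of the orbit of $i$ is a positive multiple of
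\[
\sum_Lk_L\dist(y_i,L)^{-2a},\qquad k_L=\sum_{g\ne1\text{ with axis }L}\Big(\sin\frac{\varphi_g}2\Big)^{-2a},
\]
where $L$ runs over the axes of $K$ and $\varphi_g$ is the angle of $g$. Scale so that $R_i=1$, and put $\varrho_L=\dist(\xi_i,L)\in(0,1]$.

Project onto $L^\perp$ and apply Lemma \ref{ellipsoid}. By \eqref{int1} and \eqref{int2}, the first term of $\mathcal J(\dist(y_i,L)^{-2a})$ is at most $V_2\,\Theta_{\Phi_L-1}/(1+a)$, where:
\begin{itemize}
\item $\Phi_L=\avg_\varphi\Phi(d_L|\cos\varphi|)$, with $d_L=\dist(e,L)$, if the orbit is preserved and $W_i=\R e$;
\item $\Phi_L=\avg_\varphi\Phi(|\cos\varphi|)=\pi/2$ otherwise.
\end{itemize}
For the second item, if $\dim W_i\ge2$ then $W_i$ meets $L^\perp$, so the singular values are at least $1,u$. For an exchanged orbit we use $2\log2<\pi/2$.

For $s\le1$, the equality case of Lemma \ref{ellipsoid} gives $\E\dist(s\xi_i+Z_i,L)^{-2a}=V_2$. The planar projection $\zeta'$ of $\zeta$ has $\E|\zeta'|^\beta=aB(\frac{3-a}2,a)$. So Lemma \ref{circle} shows that the last two terms of $\mathcal J$ add up to
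\[
-\frac{V_2}{1+a}\big(1+\gamma(a)\varrho_L^{-1-a}\big),\qquad
\gamma(a)=\frac{\Gamma(\frac{1+a}2)}{\Gamma(a)\Gamma(\frac{3-a}2)} .
\]
For a weighted family of axes, let $\bar\Phi$ and $X$ be the means of $\Phi_L$ and of $\varrho_L^{-3/2}$. The family contributes negatively if
\begin{equation}\label{axes}
\Theta_{\bar\Phi-1}(a)<1+\gamma(a)X .
\end{equation}

\begin{lemma}\label{reduce}
If $\bar\Phi\le2$ and \eqref{axes} holds at $a=1/2$, then it holds on $[1/2,1]$.
\end{lemma}
\begin{proof}
The function $\gamma$ is log-concave, because the trigamma function is positive and decreasing. Also $\gamma(1/2)=0.76276\ldots$ and $\gamma(1)=1$. Hence $\gamma(a)\ge\gamma(1/2)+0.2(2a-1)$. By convexity of $\Theta_D$, it suffices to check that $\frac{29}{18}(\frac12+D)<1+0.96X$, where $D=\bar\Phi-1\in[0,1]$. This follows from the inequality at $a=1/2$, which gives $X>0.116+1.427D$.
\end{proof}

At $a=1/2$, condition \eqref{axes} reads
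\[
X>\Xi(\bar\Phi),\qquad\Xi(x)=\frac{\frac{49}{45}x-1}{\gamma(1/2)} .
\]
We have $\Xi(\pi/2)<0.932$. So every single axis with $\Phi_L=\pi/2$ contributes negatively. It remains to treat the two cases in which $W_i$ is a line. All the families used below have $\bar\Phi<1.9$.

\emph{The group $T$.} The three-fold axes have $d_L^2=\frac13,\frac13,1,1$, and the two-fold axes have $d_L^2=\frac12,\frac12,1$. In each class both $d_L^2$ and $\varrho_L^2$ have mean $2/3$. By \eqref{concave},
\[
\bar\Phi\le0.8546+\log2+\tfrac14\log3<1.823 .
\]
Hence $\Xi(\bar\Phi)<1.3<(3/2)^{3/4}\le X$.

\emph{The groups $D_p$.} The vertical axis has $\Phi_L=\pi/2$. The $p$ horizontal axes have weight $1$ and $d_L=\sin\frac{(2k+1)\pi}{2p}$, $0\le k<p$. These numbers have mean square $1/2$ and product $2^{1-p}$. By \eqref{concave}, the horizontal axes have $\bar\Phi\le0.8276+(2-1/p)\log2$, and so $\Xi(\bar\Phi)\le1.85-0.989/p$.

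The vertical axis has weight at least $\sum_{k=1}^{p-1}\csc(\pi k/p)\ge\mu p$, where
\[
\mu=\tfrac12\ \ (p=2,3),\qquad\mu=0.95\ \ (p=4),\qquad\mu=1\ \ (p\ge5).
\]
For $p\ge5$, this follows because the sum is at least $p-3+2p/\pi$. Form a family from the horizontal axes and a part $\mu p$ of the vertical weight; the remaining part contributes negatively. Let $x\in(0,1]$ be $\varrho_L^2$ for the vertical axis, and let $X_h$ be the mean of $\varrho_L^{-3/2}$ over the horizontal axes. Since $\Xi$ is affine, it suffices to prove
\begin{equation}\label{dihedral}
0.932\mu+1.85-0.989/p<\mu x^{-3/4}+X_h .
\end{equation}
On the horizontal axes, $\varrho_L^2=1-\frac x2-\frac x2\cos(\varphi_0+2\pi k/p)$.

For $p=2,3$, the family has mean $\varrho_L^2$ equal to $2/3$. So the right side of \eqref{dihedral} is at least $(3/2)^{7/4}>2.03$, while the left side is less than $1.99$.

For $p\ge4$, the cosines and their cubes have mean $0$, and their squares have mean $1/2$. The function $(1-t)^{-3/4}$ lies above its cubic Taylor polynomial. Hence
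\[
x^{-3/4}+X_h\ge f(x):=x^{-3/4}+\Big(1-\frac x2\Big)^{-3/4}\Big(1+\frac{21}{64}\frac{x^2}{(2-x)^2}\Big).
\]
The second summand of $f$ is convex, so $f''\ge21/16$ on $(0,1]$. Moreover $f(2/3)>2.821$ and $|f'(2/3)|<0.2$. Therefore $f>2.821-0.016>2.8$. The right side of \eqref{dihedral} thus exceeds $2.8\mu$. The left side is less than $2.49$ for $p=4$, and less than $2.79$ for $p\ge5$.

We have shown that $\E\D(y)<0$. This proves Proposition \ref{space}.\qed

\section{The main theorem}\label{sec:main}

\begin{theo}\label{main}
There is an absolute constant $\alpha_0>0$ with the following property. Let $G$ be admissible, and suppose that one of the following holds:
\begin{itemize}
\item[(a)] $0<\alpha\le\alpha_0$;
\item[(b)] $\alpha\ge2/3$ and $\rho(\ker\tau)$ is cyclic;
\item[(c)] $\alpha\ge1$ and $d\le3$.
\end{itemize}
Then every local minimizer of $\A$ in $\Lambda^G$ is a collisionless periodic solution of the $n$-body problem.

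In particular, if $\X^G=0$ and one of {\rm(a)--(c)} holds, a collisionless $G$-equivariant solution exists if and only if $G$ is not bound to collisions.
\end{theo}
\begin{proof}
We may assume $\alpha<2$. By Propositions \ref{weak}, \ref{cyclic} and \ref{space}, the pair attached to any isolated collision is resolvable. So by Proposition \ref{blowup} there are no isolated collision times. Consequently there are no collisions away from the finitely many times fixed by reflections. A collision at one of those times would then be isolated, so there are none at all. Symmetric criticality \cite[\S3]{FT} shows that the minimizer is a solution. The last assertion follows from Lemma \ref{coercive} and coercivity.
\end{proof}

\section{Examples}

\begin{example}
Let $K\subset O(d)$ be any finite group without reflections. Take any number of free $K$-orbits of bodies, with an arbitrary mass for each orbit, and impose also $x(t+\pi)=-x(t)$ for loops of period $2\pi$. The resulting group is coercive. It is adm\-is\-si\-ble, because all collision subspaces have codimension at least $2$. If $d\ge3$ and $K$ is irreducible, there is no rotating circle. Theorem \ref{main} gives a collisionless solution for $\alpha\le\alpha_0$.
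\end{example}

\begin{example}
In $\R^3$, let $(K,K')$ be $(T,O)$ or $(D_p,D_{2p})$. Let $h\in K'\smallsetminus K$ be the half-turn about a vector $e$ as in Section 7, and put $G=K'\times\{\pm1\}$. Let $K$ fix time, and let $h$ and $-h$ act by $t\mapsto-t$ and $t\mapsto\pi-t$. As indexes take any number of copies of $G/\{\pm1,\pm h\}$, with arbitrary masses.

One body of each orbit is then on $\R e$ at time $0$, and on $e^\perp$ at time $\pi/2$. We have $\X^G=0$. Concentric circles in a generic plane through $e$ give a collisionless equivariant loop. Hence the minimizers are collisionless for all $\alpha\ge1$. The isotropy group of time $0$ has no rotating circle for any index and no free orbit, so neither \cite{FT} nor \cite{Fe3} applies.
\end{example}

\begin{example}\label{counter}
\emph{For each $\alpha\in(1,2)$ there is a group for the planar three-body problem which is not bound to collisions and has a local minimizer with collisions.}

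Take $m_1=m_2=\varepsilon$ and $m_3=1$, with period $2\pi$. Let $G$ have order $2$. It fixes time, exchanges the first two bodies, and reflects the plane in the first axis. Constant loops show that $G$ is not bound to collisions. With $y=x_1-x_3=(w,z)$,
\[
\frac{\A}{2\varepsilon}=F_\varepsilon(y)=\int_\T\Big(\frac{\dot w^2}{2+4\varepsilon}+\frac{\dot z^2}2+\frac1{|y|^\alpha}+\frac{\varepsilon}{2|2z|^\alpha}\Big)dt .
\]
The Kepler action $F_0$ has the circle $\mathcal C$ of critical loops $r_0e^{i(t+t_0)}$, where $r_0^{2+\alpha}=\alpha$. Write $y=r_0(1+\bar x+x)e^{i(t+\varphi)}$, with $\bar x$ constant and $x$ of mean zero. The second variation is
\[
r_0^2\int_\T\Big(\dot x^2-(2-\alpha)x^2+(\dot\varphi+2x)^2+(2+\alpha)\bar x^2\Big)dt .
\]
As $\alpha>1$, Wirtinger's inequality makes it coercive transversally to $\mathcal C$. So $F_0\ge F_0(\mathcal C)+c\dist(\cdot,\mathcal C)^2$ on a small closed $H^1$-neighborhood $\mathcal N$ of $\mathcal C$.

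The set $\mathcal N$ is weakly compact, so $F_\varepsilon$ has a minimizer $y_\varepsilon$ in it. There are loops arbitrarily close to $\mathcal C$ with $\int|z|^{-\alpha}<\infty$: make $z$ vanish like $|t|^q$, with $1/2<q<1/\alpha$. Hence $\limsup F_\varepsilon(y_\varepsilon)\le F_0(\mathcal C)$, and so $\dist(y_\varepsilon,\mathcal C)\to0$. For small $\varepsilon$, the loop $y_\varepsilon$ is interior to $\mathcal N$ and is therefore a local minimizer. It winds around the origin, so $z$ vanishes and the first two bodies collide.

Here $\X^{\ker\tau}\smallsetminus\Delta$ is disconnected. The group is fully uncoercive in the sense of \cite{BFT1}, and Theorem B of that paper has to be read with this group excluded.
\end{example}

\begin{thebibliography}{MRST}\setlength{\itemsep}{0pt}
\bibitem[B+]{Sy} V.~Barutello, M.~G.~Bergomi, G.~M.~Canneori, R.~Ciccarelli, D.~L.~Ferrario, S.~Terracini, P.~Vertechi, Equivariant optimisation for the gravitational $n$-body problem: a computational factory of symmetric orbits, \emph{Commun. Nonlinear Sci. Numer. Simul.} 152 (2026), 109180.
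\bibitem[BFT1]{BFT1} V.~Barutello, D.~L.~Ferrario, S.~Terracini, Symmetry groups of the planar three-body problem and action-minimizing trajectories, \emph{Arch. Ration. Mech. Anal.} 190 (2008); arXiv:math/0404514.
\bibitem[BFT2]{BFT2} V.~Barutello, D.~L.~Ferrario, S.~Terracini, On the singularities of generalized solutions to $n$-body-type problems, \emph{Int. Math. Res. Not.} (2008); arXiv:math/0701174.
\bibitem[C]{Ch} A.~Chenciner, Action minimizing solutions of the Newtonian $n$-body problem: from homology to symmetry, \emph{Proc. ICM 2002}, vol.~III; arXiv:math/0304449.
\bibitem[F1]{Fe1} D.~L.~Ferrario, Symmetric periodic orbits for the $n$-body problem: some preliminary results, arXiv:math/0208188.
\bibitem[F2]{Fe2} D.~L.~Ferrario, Symmetry groups and non-planar collisionless action-minimizing solutions of the three-body problem in three-dimensional space, \emph{Arch. Ration. Mech. Anal.} 179 (2006); arXiv:math/0407461.
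\bibitem[F3]{Fe3} D.~L.~Ferrario, Transitive decomposition of symmetry groups for the $n$-body problem, \emph{Adv. Math.} 213 (2007); arXiv:math/0603684.
\bibitem[FT]{FT} D.~L.~Ferrario, S.~Terracini, On the existence of collisionless equivariant minimizers for the classical $n$-body problem, \emph{Invent. Math.} 155 (2004), 305--362.
\bibitem[FGN]{FGN} G.~Fusco, G.~F.~Gronchi, P.~Negrini, Platonic polyhedra, topological constraints and periodic solutions of the classical $N$-body problem, \emph{Invent. Math.} 185 (2011); arXiv:0903.1397.
\bibitem[L]{La} N.~S.~Landkof, \emph{Foundations of Modern Potential Theory}, Springer, 1972.
\bibitem[M]{Ma} C.~Marchal, How the method of minimization of action avoids singularities, \emph{Celestial Mech. Dynam. Astronom.} 83 (2002), 325--353.
\bibitem[MRST]{MRST} M.~G.~Mora, L.~Rondi, L.~Scardia, E.~G.~Tolotti, Nonlocal anisotropic Riesz interactions with a physical confinement, arXiv:2507.07710.
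\end{thebibliography}
\end{document}
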